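# The branch set of a stationary integral varifold has codimension at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a stationary integral $m$-varifold in an open subset of Euclidean space, with arbitrary codimension and multiplicity. We prove that the singular points admitting a planar tangent cone form a set of Hausdorff dimension at most $m-2$. This is sharp. Outside a set of dimension at most $m-2$, tangent cones are unique with a power rate of convergence, and the singular set lies in countably many $C^{1,\alpha}$ submanifolds of dimension $m-1$. In particular, the singular set is countably $\mathcal H^{m-1}$-rectifiable.

## 1. Introduction

Let $m\ge2$ and $n\ge1$. Let $V$ be a stationary integral $m$-varifold in an open set $U\subset\mathbb R^{m+n}$, with weight $\mu$. A point of $\operatorname{spt}\mu$ is *regular* if near it $V$ is an integer multiple of a smooth embedded minimal submanifold. The other points of $\operatorname{spt}\mu$ form $\operatorname{Sing}V$.

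The *branch set* $\operatorname{Br}V$ consists of the singular points at which at least one tangent cone is a multiple of a plane. An *open book* is a stationary cone that is a finite sum of half-planes with a common $(m-1)$-dimensional boundary.

### Previous results

* Hirsch and Spolaor [HS1] proved $\mathcal H^m(\operatorname{Sing}V)=0$ for stationary integral currents of codimension one and density at most $2$.
* Two OpenAI preprints removed these restrictions. They prove $\mathcal H^m(\operatorname{Sing}V)=0$ [O1] and then $\dim_{\mathcal H}\operatorname{Sing}V\le m-1$ [O2] for every $V$, as conjectured in [BDD]. This is the best general bound I know, also for $\operatorname{Br}V$. It does not imply rectifiability or $\sigma$-finite $\mathcal H^{m-1}$ measure.
* Krummel, Minter and Wickramasekera [KMW] proved the bound $m-2$ for branch points in classes of varifolds with an $\varepsilon$-regularity property. By [BMW], two-valued Lipschitz graphs form such a class. Small catenoids show that the property fails in general, already for multiplicity two. For area-minimizing currents the bound is due to Almgren [Alm, DS].
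* The points at which no tangent cone is an open book form a set of dimension at most $m-2$ [Alm]. Naber and Valtorta [NV] proved that $\operatorname{Sing}V\setminus\operatorname{Br}V$ is $(m-1)$-rectifiable, and that the *spine* of the tangent cones is unique $\mathcal H^{m-1}$-a.e. on it. Simon [Si2] proved uniqueness of cylindrical tangent cones in multiplicity one classes, under an integrability condition.

### New results

**Theorem 1.** *For every $V$ as above:*

1. $\dim_{\mathcal H}\operatorname{Br}V\le m-2$.
2. *There is a set $Z$ with $\dim_{\mathcal H}Z\le m-2$ such that, at each point of $\operatorname{Sing}V\setminus Z$, the tangent cone is unique and is a non-planar open book. The set $\operatorname{Sing}V\setminus Z$ is covered by countably many $(m-1)$-dimensional submanifolds, each of class $C^{1,\alpha}$ for some $\alpha>0$.*

*In particular, $\operatorname{Sing}V$ is countably $\mathcal H^{m-1}$-rectifiable.*

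The bound is sharp even in the setting of [HS1]: take the union of a non-planar minimal disk in $\mathbb R^3$ and one of its tangent planes, times $\mathbb R^{m-2}$. The theorem also gives $\dim_{\mathcal H}\operatorname{Sing}V\le m-2$ whenever no tangent cone is a non-planar open book. This includes Almgren's theorem in Euclidean space.

Write $\mathbf B_r(p)$ for ambient balls and $\mu_{p,r}(E)=r^{-m}\mu(p+rE)$. Set
$$\phi(t)=(1-t^2)_+^4,\qquad \psi(t)=8(1-t^2)_+^3,\qquad 
\Theta(p,r)=\frac{\int\phi(|X|)\,d\mu_{p,r}}{\int_{\mathbb R^m}\phi(|x|)\,dx}.$$
As $r\downarrow0$, $\Theta(p,r)$ decreases to the density $\Theta(p)$.

**Theorem 2.** *For every $s>m-2$ there is $\alpha=\alpha(m,n,s)\in(0,1)$ with the following property. At $\mathcal H^s$-a.e. $p\in\operatorname{spt}\mu$ the tangent cone $\mathbf C_p$ is unique and is an open book, possibly planar. Moreover, for all small $r$ and all Lipschitz $g$ vanishing outside $\mathbf B_1$,*
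$$\Theta(p,r)-\Theta(p)\le c_pr^{2\alpha},\qquad
\Big|\int g\,d\mu_{p,r}-\int g\,d\|\mathbf C_p\|\Big|\le c_pr^\alpha\operatorname{Lip}g.\tag{1.1}$$

### Inputs and method

Theorem 2 uses only classical varifold theory [All1, Si1] and the Calderón–Zygmund inequality. Its new ingredient is Lemma 2.2, which bounds the distance of a density ratio from $\frac12\mathbb Z$ by terms controlled by the monotonicity formula. We combine it with cone splitting and a covering argument in the style of [CN]. This disposes of the branch points with slow decay.

Theorem 1 uses one recent result in addition: the signed excess theorem of the preprint [O1], stated below as Theorem S and not reproved here. With it we show that every remaining branch point has a finite frequency strictly larger than one.

The frequency method is Almgren's. Correcting a minimal graph by a Jacobi field comes from [BDF, O1]. The signed mass in the frequency and the weight $1/a$ come from [O1, O2]. Measure-valued blow-ups come from [HS2, O2]. In place of a center manifold we use a sequence of exactly minimal graphs on slowly shrinking balls.

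## 2. Quantization of density ratios

Let $P$ be the orthogonal projection onto the tangent plane of $V$, let $P^\perp=\mathrm{Id}-P$, and let $\operatorname{div}_VY=\operatorname{tr}(P\,DY)$. The monotonicity formula says that $r\partial_r\Theta(p,r)$ is a fixed positive multiple of $\int\psi(|X|)|P^\perp X|^2d\mu_{p,r}$. Hence
$$r^{-m-2}\int_{\mathbf B_r(p)}|P^\perp(X-p)|^2\,d\mu\le C\big(\Theta(p,4r)-\Theta(p,2r)\big).\tag{2.1}$$

The first lemma is a form of Allard's strong constancy lemma [All2]; compare [O1, §2].

**Lemma 2.1.** *Let $\Omega'\Subset\Omega$ be bounded open boxes in $\mathbb R^m$. Suppose $\nu\in L^1(\Omega)$ takes nonnegative integer values and $|\int\nu\,\partial_ig|\le E\|g\|_{C^1}$ for all $i$ and all $g\in C^1_c(\Omega)$. Then there is an integer $k\ge0$ such that, for all such $g$,*
$$\Big|\int(\nu-k)g\Big|\le CE\|g\|_{C^1},\qquad |\{\nu\ne k\}\cap\Omega'|\le CE,\qquad \int_{\Omega'}|\nu-k|\le C(1+k)E,$$
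*where $C=C(\Omega,\Omega')$.*

*Proof.* Fix $0\le g_0\in C_c^\infty(\Omega)$ with integral one, and put $c=\int\nu g_0$. Integrating one variable at a time, write $g-(\int g)g_0=\operatorname{div}Y$ with $Y$ compactly supported in $\Omega$ and $\|Y\|_{C^1}\le C\|g\|_{C^1}$. This gives
$$\Big|\int(\nu-c)g\Big|\le CE\|g\|_{C^1}.\tag{2.2}$$

Take a box $\Omega'\Subset\Omega''\Subset\Omega$ and $\chi\in C_c^\infty(\Omega)$ equal to one on $\Omega''$. Put $u=\chi(\nu-c)$. For smooth $g$ on $\mathbb R^m$, the hypothesis and (2.2) give $|\int u\,\partial_ig|\le CE\|g\|_{C^1(\Omega)}$. Subtracting a constant from $g$ replaces the right side by $CE\|\nabla g\|_\infty$.

By Hahn–Banach, $\partial_iu=\sum_j\partial_jF_{ij}$ on $\mathbb R^m$ for measures $F_{ij}$ of mass at most $CE$. Thus $\hat u=\sum\xi_i\xi_j|\xi|^{-2}\hat F_{ij}$. Mollify, apply the weak $(1,1)$ inequality and pass to the limit. We obtain $|\{|u|\ge t\}|\le CE/t$ for $t>0$.

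Let $k$ be an integer nearest to $c$. On $\Omega''$ we have $|u|\ge|k-c|$, and $|u|\ge\frac12$ where $\nu\ne k$. Hence $|k-c|\le CE$ and $|\{\nu\ne k\}\cap\Omega''|\le CE$. This proves the first two claims. For the third, integrate $|\nu-k|\le\nu-k+2k\mathbf 1_{\{\nu\neq k\}}$ against a cutoff supported in $\Omega''$ and equal to one on $\Omega'$. ∎

**Lemma 2.2.** *Suppose $\mathbf B_{2m}(0)\Subset U$, and let $e_2,\dots,e_m$ be orthonormal vectors. Then*
$$\operatorname{dist}\big(\Theta(0,1),\tfrac12\mathbb Z\big)\le C(m,n)E,\qquad E=\int_{\mathbf B_{2m}}\Big(|P^\perp X|^2+\sum_{i=2}^m|P^\perp e_i|^2\Big)d\mu .$$

*Proof.* Let $L=\operatorname{span}(e_2,\dots,e_m)\cong\mathbb R^{m-1}$. Write $X=\xi+x'$ with $\xi\perp L$ and $x'\in L$. Put $t=|\xi|$ and $\sigma=|P^\perp\xi|^2+\sum_{i\ge2}|P^\perp e_i|^2$. Then
$$\int_{\mathbf B_{2m}}\sigma\,d\mu\le CE,\qquad \operatorname{div}_V\xi=1+\sum_{i\ge2}|P^\perp e_i|^2.$$

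*Step 1: moving the test function away from $L$.* Regard $\Phi=\phi(|X|)$ as a function of $(t,x')$. Fix $g_0\in C_c^\infty(\frac12,1)$ with integral one, and set
$$\tilde\Phi(t,x')=g_0(t)\int_0^\infty\Phi(s,x')\,ds,\qquad \chi(t,x')=\frac1t\int_0^t(\Phi-\tilde\Phi)(s,x')\,ds.$$
The function $\chi$ vanishes if $t\ge1$ or $|x'|\ge1$. Its even extension in $t$ is $C^2$, so $|\partial_t\chi|\le Ct$ and $|P^\perp\nabla\chi|\le C\sqrt\sigma$. Therefore
$$\operatorname{div}_V(\chi\xi)=\chi\operatorname{div}_V\xi+t\,\partial_t\chi-P^\perp\xi\cdot P^\perp\nabla\chi=\Phi-\tilde\Phi+O(\sigma).$$
Stationarity gives $\int\Phi\,d\mu=\int\tilde\Phi\,d\mu+O(E)$.

*Step 2: counting sheets.* Consider the map $\Pi(X)=(t,x')$ over the box $\Omega=(\frac14,2)\times(-2,2)^{m-1}$. The gradients of its components are $e_1:=\xi/t$ and $e_2,\dots,e_m$. Its tangential Jacobian is
$$\det(\delta_{ij}-P^\perp e_i\cdot P^\perp e_j)^{1/2}=1+O(\sigma).$$
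Also $\operatorname{div}_Ve_1=t^{-1}\sum_{i\ge1}|P^\perp e_i|^2=O(\sigma)$. Thus, for $g\in C^1_c(\Omega)$ and $1\le i\le m$,
$$\operatorname{div}_V\big((g\circ\Pi)e_i\big)=(\partial_ig)\circ\Pi+O(\sigma\|g\|_{C^1}).$$

By the area formula, $\Pi_\#\mu$ differs on $\Omega$ from $\nu\,dt\,dx'$ by a measure of total variation at most $CE$. Here $\nu$ counts preimages with their integer multiplicities. So Lemma 2.1 applies, and for some integer $k$,
$$\int\tilde\Phi\,d\mu=k\int_\Omega\tilde\Phi+O(E)=\frac k2\int_{\mathbb R^m}\phi(|x|)\,dx+O(E).\qquad∎$$

## 3. Proof of Theorem 2

Call $q_0,\dots,q_{m-1}$ *$d$-independent* if each $q_i$, $i\geq1$, has distance at least $d$ from the affine span of its predecessors. A set of diameter at most $r$ with no $\rho r$-independent $m$-tuple lies within $\rho r$ of an affine $(m-2)$-plane. It can therefore be partitioned into at most $C\rho^{2-m}$ sets of diameter at most $\rho r$.

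Outside a set of dimension at most $m-2$, some tangent cone is an open book, so $\Theta\in\frac12\mathbb Z$. Put $W(q,r)=\Theta(q,r)-\Theta(q)$ and $\Lambda=12m$. After a countable decomposition and a dilation, it suffices to treat a set $Y_0$ of diameter at most one such that:

* $\Theta$ is a constant element of $\frac12\mathbb Z$ on $Y_0$;
* $\mathbf B_\Lambda(q)\Subset U$ and $W(q,\Lambda)\le\frac18$ for $q\in Y_0$.

Let $\rho\le1/\Lambda$ and $r\le1$. Suppose $q_0,\dots,q_{m-1}\in Y_0$ are $\rho r$-independent and have mutual distances at most $r$. Apply Lemma 2.2 at center $q_0$ and scale $r$, with an orthonormal basis of the span of the $q_i-q_0$. Since $q_i-q_0=(X-q_0)-(X-q_i)$, inequality (2.1) gives
$$W(q_0,r)\le C_\rho\sum_{i=0}^{m-1}\big(W(q_i,\Lambda r)-W(q_i,r)\big).\tag{3.1}$$
Fix $\gamma\in(0,1)$ with $mC_\rho\gamma<1-\gamma$.

For $Y\subset Y_0$ of diameter at most $r$, put $w(Y,r)=\sup_YW(\cdot,\Lambda r)$ and
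$$Y'=\{q\in Y:W(q,r)>(1-\gamma)w(Y,r)\}.$$
By (3.1), $Y'$ contains no $\rho r$-independent $m$-tuple. Partition $Y'$ into at most $C\rho^{2-m}$ sets of diameter at most $\rho r$. Partition $Y\setminus Y'$ into at most $C\rho^{-m-n}$ such sets, and call the latter *improved*. Every piece has $w(\cdot,\rho r)\le w(Y,r)$, and an improved piece has $w(\cdot,\rho r)\le(1-\gamma)w(Y,r)$.

Iterate, starting from $(Y_0,1)$. For a piece $Y$ of generation $k$, let $i(Y)$ be the number of improved pieces in its ancestry, including itself. By induction,
$$\sum_{Y\text{ of generation }k}\rho^{(n+2)i(Y)}\le(2C\rho^{2-m})^k .$$
Put $\tau=(s-m+2)/(2n+4)$, and choose $\rho$ so that $2C\rho^{(s-m+2)/2}\le\frac12$. The pieces of generation $k$ with $i(Y)\le\tau k$ then satisfy $\sum(\operatorname{diam}Y)^s\le2^{-k}$.

Hence $\mathcal H^s$-a.e. $p\in Y_0$ lies in only finitely many such pieces. For these $p$ we have $W(p,\rho^k)\le(1-\gamma)^{\tau k}$ for large $k$. This is the first estimate in (1.1).

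For $g\in C^1_c(\mathbf B_1)$, stationarity applied to $g(X)X$ gives
$$r\partial_r\int g\,d\mu_{p,r}=-\int P^\perp X\cdot\nabla g\,d\mu_{p,r}.$$
By (2.1) and Cauchy–Schwarz, the right side is $O(r^\alpha\operatorname{Lip}g)$. Integration in $r$ gives the second estimate in (1.1). It also shows that all tangent cones at $p$ have the same weight. Being rectifiable, they coincide. ∎

Let $\mathcal F$ be the set of branch points satisfying (1.1) for some $\alpha>0$. Theorem 2 gives
$$\dim_{\mathcal H}(\operatorname{Br}V\setminus\mathcal F)\le m-2.\tag{3.2}$$
Sections 4–6 prove that $\dim_{\mathcal H}\mathcal F\le m-2$.

Fix $p\in\mathcal F$. Choose coordinates $X=(x,y)\in\mathbb R^m\times\mathbb R^n$ with $p=0$ and $\mathbf C_p=Q|\mathbb R^m\times\{0\}|$. Suppose $X_0\in\operatorname{spt}\mu_{0,r}$ has $|X_0|\le\frac12$ and distance $d$ from this plane. Testing (1.1) with $(d-|X-X_0|)_+$ gives $d^{m+1}=O(r^\alpha)$. So for some $\beta\in(0,1)$,
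$$|y|\le|x|^{1+\beta}\quad\text{on }\operatorname{spt}\mu\text{ near }0.\tag{3.3}$$

## 4. Estimates over a minimal graph

### 4.1. Notation and the signed excess theorem

Let $S$ be an $m$-dimensional graph with nearest point projection $\pi$. Put $z=X-\pi(X)$. Let $K_z$ be the shape operator, $\langle K_z\tau,\tau'\rangle=\langle\mathrm{II}(\tau,\tau'),z\rangle$. For $\tau\in T_{\pi(X)}S$ write
$$P\tau=\tau-B\tau+\Gamma\tau,$$
with $B\tau$ tangent and $\Gamma\tau$ normal to $S$. Put $e=\operatorname{tr}B$. From $P^2=P$ we get $\Gamma^T\Gamma=B-B^2\le B$. Define measures on $S$ by
$$\mathsf H=\pi_\#(|z|^2\mu),\quad \mathsf I=\pi_\#(\Gamma^Tz\,\mu),\quad \mathsf B=\pi_\#(B\mu),\quad \mathsf D=\operatorname{tr}\mathsf B,\quad \mathsf M=\pi_\#\mu-Q\operatorname{vol}_S .$$
Then
$$\begin{pmatrix}\mathsf B&\mathsf I\\ \mathsf I^T&\mathsf H\end{pmatrix}\text{ is positive semidefinite.}\tag{4.1}$$

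**Theorem S** ([O1, Theorem 3.1], restated in [O2, §3]). *Fix $m,n,Q$ and $\kappa>0$. There are an integer $J$, positive constants $c_0,d_0,C_Q$, and a function $\omega$ with*
$$\omega(d)=O(|\log d|^{-k})\quad\text{as }d\downarrow0,\text{ for every }k,\tag{4.2}$$
*such that the following holds. Let $S$ be the graph of $f$, with $|Df|\le c_0$ and $|D^kf|\le1$ for $2\le k\le J$. Suppose $S$ is minimal on a geodesic ball $\mathcal B$ of radius $5l$, and let $V$ be a stationary integral varifold in the normal tube over $\mathcal B$. If $d\le d_0$ and*
$$(|\mathsf M|+\mathsf D+\mathsf H)(\mathcal B)\le d\,l^m,\qquad l+\sup_{\operatorname{spt}\mu}|z|\le d^\kappa,$$
*then*
$$\int w\,d(2\mathsf M-\mathsf D-C_Q\mathsf H)\le d\,\omega(d)\,l^m$$
*for every $w$ supported in the concentric ball of radius $l/2$ with $0\le w\le1$ and $\operatorname{Lip}w\le1/(2l)$.*

The original also allows non-minimal $S$. It uses coordinate balls of radii $4l$ and $l$, and I have left room to pass to geodesic balls. Its rate is $\omega(d)=\exp(-F_Q(\log\frac1d))$, where $F_Q(T)=\exp_{2Q}\big(\sqrt{\log_{2Q}T}\big)$ and subscripts denote iteration. Since $F_Q(T)/\log T\to\infty$, (4.2) holds.

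We fix $\kappa=1/(8m)$. We may assume that $J\ge10$, that $\omega$ is nondecreasing, and that $\omega(d)\ge d$. In Sections 4 and 5, constants $C$ depend only on $m,n,Q$.

Fix a small $\eta_*=\eta_*(m,n,Q)$. Fix $R_*\le1$ so small that (3.3) holds in $\mathbf B_{4R_*}$, that $R_*^\beta\le\eta_*$, and that the mass ratios of the balls $\mathbf B_r(0)$, $r\le4R_*$, are within $\eta_*$ of $Q$.

**Definition.** A *reference of radius $R\le R_*$ and curvature $\eta\in(0,\eta_*]$* is the graph $S$ of a smooth $f:\mathbb R^m\to\mathbb R^n$ with
$$|f(0)|\le\eta_*R,\qquad |Df|\le\eta_*,\qquad |D^kf|\le(\eta/R)^{k-1}\quad(2\le k\le J),$$
such that $S(R)$ is minimal. Here $S(r)$ is the closed geodesic ball of radius $r$ about $(0,f(0))$.

For such $S$ we restrict $\mu$ to $\mathbf B_{2R}$. The support over $S(R)$ lies in $\mathbf B_{3R/2}$, so fields supported over $S(R)$ are admissible variations. We identify functions on $S$ with their compositions with $\pi$. Define the scale-invariant height and first moment
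$$\delta(S,R)=R^{-1}\sup\{|z|:X\in\operatorname{spt}\mu,\ \pi(X)\in S(R)\},$$
$$b(S,R)=R^{-m-1}\sup\Big\{\int\langle z,\varphi\rangle\,d\mu:\ \varphi\in C^1(S;\mathbb R^{m+n}),\ \operatorname{spt}\varphi\subset S(R),\ |\varphi|+R|d\varphi|\le1\Big\}.$$
Also put $\|g\|_R=\sum_{k=0}^JR^{k-1}\sup|D^kg|$.

**Standing assumption for this section.** $S$ is a reference of radius $R$ and curvature $\eta$, and
$$0<\varepsilon\le\tfrac1{100},\qquad \delta(S,R)\le\delta,\qquad 0<\delta\le\varepsilon^{C_0}.$$
In each lemma $C_0=C_0(m,n,Q)$ is taken sufficiently large. We dilate so that the radius becomes one. The letter $R$ still denotes the original radius.

### 4.2. First variation

Over $S(1)$ we have $\operatorname{tr}K_z=0$ and $|\mathrm{II}|+|\nabla\mathrm{II}|\le C\eta$. Put $T_z=\mathrm{Id}-K_z$. The differential of $\pi$ is $T_z^{-1}$ on tangent vectors and zero on normal vectors. For an orthonormal tangent frame $\tau_i$ and any $\varphi:S\to\mathbb R^{m+n}$, it follows that
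$$\operatorname{div}_V\varphi=\sum_i\langle P\tau_i,d\varphi(T_z^{-1}\tau_i)\rangle.\tag{4.3}$$
For the field $z$ and the tangential Jacobian of $\pi$ we get
$$\operatorname{div}_Vz=e+O(\eta|z|e+\eta|z|^2),\qquad J_V\pi=\frac{\det(\mathrm{Id}-B)^{1/2}}{\det T_z}=1+O(e+|z|^2).\tag{4.4}$$

For a tangent field $Y$ on $S$ we have, as in [O1, §2],
$$\operatorname{div}_V(T_zY)=\operatorname{div}_SY-B:\nabla Y+O\big(\eta(e+|z|^2)|Y|+|z|e|\nabla Y|\big).\tag{4.5}$$
Indeed, the derivative of $T_zY$ in the direction $T_z\tau$ is
$$T_z\nabla_\tau Y-(\nabla_\tau K)_zY+\mathrm{II}(\tau,T_zY),$$
and its derivative in a normal direction $v$ is $-K_vY$. The map $\tau\mapsto(\nabla_\tau K)_zY$ is trace free by the Codazzi equation and minimality. The two off-diagonal blocks cancel against $P$ up to $O(\eta|z|\sqrt e\,|Y|)$. This gives (4.5).

Let $\mathcal L\varphi=\Delta^\perp\varphi+\sum_{i,j}\langle\mathrm{II}_{ij},\varphi\rangle\mathrm{II}_{ij}$ be the Jacobi operator. For a normal field $\varphi$, (4.3) and the product rule give, up to errors $O((e+|z|^2)\|\varphi\|_{C^2})$,
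$$\operatorname{div}_V\varphi=\Gamma:\nabla^\perp\varphi-\operatorname{tr}(K_\varphi K_z),\qquad
\operatorname{div}_V\sum_i\langle z,\nabla_i^\perp\varphi\rangle\tau_i=\Gamma:\nabla^\perp\varphi+\langle z,\Delta^\perp\varphi\rangle .$$
Subtracting and integrating, for $\varphi$ supported in $S(1)$,
$$\Big|\int\langle z,\mathcal L\varphi\rangle\,d\mu\Big|\le C\|\varphi\|_{C^2}\,(\mathsf D+\mathsf H)(\operatorname{spt}\varphi).\tag{4.6}$$

**Lemma 4.1.** *Let $E\subset S(1-\varepsilon)$ be Borel, and let $E^t$ be its $t$-neighborhood in $S$. Then*
$$\sup_{\operatorname{spt}\mu\cap\pi^{-1}E}|z|^2\le C\varepsilon^{-m}\mathsf H(E^{\varepsilon/4}),\quad \mathsf D(E)\le C\varepsilon^{-2}\mathsf H(E^{\varepsilon/4}),\quad |\mathsf M|(E)\le C(\mathsf D+\mathsf H)(E^{\varepsilon/4}).\tag{4.7}$$
*Put $\mathcal R=\varepsilon^{-C}\delta^2\omega(\delta)$. For tangent fields $Y$ and functions $w\ge0$ supported in $S(1-\varepsilon)$, with $C^1$ norms at most one,*
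$$\begin{aligned}
\int\operatorname{div}_SY\,d\mathsf H+2\int Y\cdot d\mathsf I&=O(\mathcal R),&&\text{(a)}\\
\int w\,d\mathsf D+\int\nabla w\cdot d\mathsf I&=O\Big(\eta\int w\,d\mathsf H+\mathcal R\Big),&&\text{(b)}\\
\int\operatorname{div}_SY\,d\mathsf M-\int\nabla Y:d\mathsf B&=O\Big(\eta\int|Y|\,d(\mathsf D+\mathsf H)+\mathcal R\Big),&&\text{(c)}\\
\int w\,d(2\mathsf M-\mathsf D)&\le C\eta\int w\,d\mathsf H+\mathcal R.&&\text{(d)}
\end{aligned}$$

*Proof.* We have $\nabla|z|^2=2z$ and, by (4.4), $\operatorname{div}_Vz\ge e/2-C|z|^2$. So $|z|^2\exp(Ct)$ is subharmonic on the product $V\times\mathbb R$. The mean value inequality for stationary varifolds gives the first bound in (4.7). Testing stationarity with $\chi^2z$, for a cutoff $\chi$ on $S$, gives the second.

By (4.4) and the area formula, $|\pi_\#\mu-\nu\operatorname{vol}_S|\le C(\mathsf D+\mathsf H)$ for a function $\nu$ with nonnegative integer values. Write $\operatorname{vol}_S=a\,dx$ in normal coordinates at $(0,f(0))$. Formula (4.5) with $Y=a^{-1}g\,\partial_i$ gives
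$$\Big|\int\nu\,\partial_ig\,dx\Big|\le C\|g\|_{C^1}(\mathsf D+\mathsf H)(\operatorname{spt}g).$$
Cover $S(1-\varepsilon)$ by a grid of cubes of side $c\varepsilon$, with neighbors overlapping in a fixed fraction of their volume. Apply the rescaled Lemma 2.1 to each cube and its double.

The exceptional sets have measure at most $\varepsilon^{-C}\delta^2\ll\varepsilon^m$. Hence all cubes give the same integer $k$, and
$$|\pi_\#\mu-k\operatorname{vol}_S|(S(\tfrac12))\le(1+k)\varepsilon^{-C}\delta^2.$$
The choice of $\eta_*$ and $R_*$ forces $k=Q$. Summing over the cubes that meet $E$ proves the third bound. Applying these bounds with smaller $\varepsilon$, we also get
$$(|\mathsf M|+\mathsf D+\mathsf H)(S(1-\varepsilon/2))\le\varepsilon^{-C}\delta^2.\tag{4.8}$$

For (a), (b) and (c), test stationarity with $|z|^2Y$, $wz$ and $T_zY$, and use (4.3)–(4.5). Besides the displayed terms containing $\eta$, the errors are at most $C\int|z|(e+|z|^2)\,d\mu$, taken over $S(1-\varepsilon)$. This is at most $\varepsilon^{-C}\delta^3$.

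For (d), put $\ell=\delta^{1/(2m)}\ll\varepsilon$. Take a partition of unity $\chi_i$ on $\operatorname{spt}w$, subordinate to balls of radius $\ell/2$, with $|\nabla\chi_i|\le C/\ell$. Arrange that the concentric balls $\mathcal B_i$ of radius $5\ell$ have bounded overlap. Put
$$d_i=\delta^2+\ell^{-m}(|\mathsf M|+\mathsf D+\mathsf H)(\mathcal B_i).$$
By (4.8), $\delta^2\le d_i\le\delta$ and $\sum_i\ell^md_i\le\varepsilon^{-C}\delta^2$.

Dilate by the factor $\eta$. Then $|D^kf|\le1$ for $2\le k\le J$. With $l=\eta\ell$ we have $l+\sup|z|\le2\ell\le d_i^\kappa$. So Theorem S applies to the part of $V$ over $\mathcal B_i$, with test function $w\chi_i/C$. Undoing the dilation,
$$\int w\chi_i\,d(2\mathsf M-\mathsf D-C_Q\eta^2\mathsf H)\le C\ell^md_i\,\omega(\delta).$$
Summing over $i$ proves (d). ∎

### 4.3. The frequency

In normal coordinates at $(0,f(0))$, let $\mathbf x=\sum x_i\partial_i$ and $\operatorname{vol}_S=a\,dx$. Then $|\mathbf x|$ is the geodesic distance from the center, and on $S(1)$,
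$$\operatorname{div}_S(\mathbf x/a)=m/a,\qquad \|a-1\|_{C^2}+|\nabla\mathbf x-\mathrm{Id}|\le C\eta.$$
Put $\phi_r=\phi(|\mathbf x|/r)$ and $\psi_r=\psi(|\mathbf x|/r)$, so that $\nabla\phi_r=-r^{-2}\psi_r\mathbf x$. Define
$$H=r^{-m}\!\int\frac{\psi_r}a\,d\mathsf H,\qquad I=r^{-m}\!\int\frac{\psi_r}a\,\mathbf x\cdot d\mathsf I,\qquad G=r^{-m}\!\int\frac{\psi_r}a\,\mathbf x\otimes\mathbf x:d\mathsf B,$$
$$D=r^{2-m}\!\int\frac{\phi_r}a\,d\mathsf D,\qquad A=2r^{2-m}\!\int\frac{\phi_r}a\,d\mathsf M .$$
These are $C^1$ functions of $r$ and scale like length squared. We add a subscript $S$ when needed. Where $H>0$, put $N=A/H$ and $F=I/H$. A dot denotes $r\partial_r$.

The function $r^mH$ is nondecreasing. For small $\varepsilon$ and $\frac12\le r\le1$, the first bound in (4.7) gives
$$\delta(S,(1-\varepsilon)r)\le\varepsilon^{-m-3}H(r)^{1/2}/r.\tag{4.9}$$

**Lemma 4.2.** *Let $\varepsilon$ be sufficiently small and put $H_1=H(1-\varepsilon)$. Suppose $\mathcal R\le\eta H_1$ and $N(1-\varepsilon)\le\varepsilon^{-1/2}$. Then, for $(1-\varepsilon)^4\le r\le1-\varepsilon$,*
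$$H\ge H_1/2,\qquad N\ge-C,\qquad |\dot H/H-2F|\le C\eta,\tag{4.10}$$
$$\dot N\ge2(F-1)(F-N)-C\eta(1+|N|+|F|),\tag{4.11}$$
$$\dot N\ge(F-N)^2-C\eta N\qquad\text{wherever }N\ge1.\tag{4.12}$$

*Proof.* Let $\frac14\le r\le1-\varepsilon$. In Lemma 4.1, use (a) with $\psi_r\mathbf x/a$, (b) and (d) with $\phi_r/a$, and (c) with $\phi_r\mathbf x/a$. This gives
$$\begin{gathered}\dot H=2I+O(\mathcal R),\qquad D=I+O(\eta H+\mathcal R),\qquad A\le D+C(\eta H+\mathcal R),\\
\dot A=2A+2G-2D+O(\eta D+\eta H+\mathcal R).\end{gathered}\tag{4.13}$$
In the second relation, the extra term $\int\phi_r\nabla(1/a)\cdot d\mathsf I$ is $O(\eta H+\mathcal R)$ by another use of (a). Also $I^2\le GH$ by (4.1).

On this range $H\le CH_1$, so (4.13) implies $\dot A-2A\ge G-CH_1$. By (4.7) with $\frac1{100}$ in place of $\varepsilon$, we have $|A(\frac14)|\le CH_1$. Integration gives
$$r^{-2}A(r)\ge\int_{1/4}^rG\,\frac{dt}t-CH_1 .$$
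Thus $A\ge-CH_1$ and $\int_{1/4}^{1-\varepsilon}G\,dt/t\le C\varepsilon^{-1/2}H_1$. Since $|\dot H|\le2\sqrt{GH}+C\mathcal R$, Cauchy–Schwarz gives $|H-H_1|\le C\varepsilon^{1/4}H_1$ on $[(1-\varepsilon)^4,1-\varepsilon]$. This proves (4.10).

Dividing (4.13) by $H$ and using $G/H\ge F^2$ gives (4.11), and also $u:=F-N\ge-C\eta$. If $N\ge1$, then
$$2(F-1)(F-N)=2u^2+2(N-1)u\ge2u^2-C\eta N.$$
Absorbing $C\eta|u|$ gives (4.12). ∎

### 4.4. Recentering

**Lemma 4.3.** *Put $b=b(S,1)$.*

1. *On $S(1-\varepsilon)$ we have $|y|\le\varepsilon^{-C}(R^\beta+b+\delta^2)$. The same bound holds for $\delta(S,1-\varepsilon)$.*
2. *There is a smooth graph $S'=\operatorname{graph}f'$ such that $S'(1-\varepsilon)$ is minimal and*
$$\zeta:=\|f'-f\|_1\le\varepsilon^{-C}(b+\delta^2),\qquad b(S',1-\varepsilon)\le\varepsilon^{-C}\delta^2 .$$
3. *If $\zeta\le\delta$, then $|H_{S'}-H_S|+|A_{S'}-A_S|\le C\zeta\delta$ for $\frac12\le r\le(1-\varepsilon)^2$.*

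*Proof.* Put $\Omega_k=S(1-k\varepsilon/10)$, and note that $b\le C\delta$. We use Lemma 4.1 with $\varepsilon/10$.

By interior regularity, each derivative of $f$ is bounded over $\Omega_1$ by a power of $1/\varepsilon$. Interior elliptic estimates on balls of radius $c\varepsilon$ then give the following fact. If a distribution $v$ solves $\Delta_Sv=0$ or $\mathcal Lv=0$ inside $\Omega_k$, and $|v(\varphi)|\le t\|\varphi\|_{C^1}$, then $v$ is smooth and $\|v\|_{C^{J+2}(\Omega_{k+1})}\le\varepsilon^{-C}t$.

(1) The coordinates $y$ are harmonic on $S(1)$. For scalar $\varphi$ supported in $\Omega_1$,
$$Q\int_Sy\,\varphi=\int\big(y(X)-y(z)\big)\varphi\,d\mu-\int y\,\varphi\,d\mathsf M.$$
By (3.3) and (4.8), this is at most $C(R^\beta+b+\varepsilon^{-C}\delta^2)\|\varphi\|_{C^1}$ in norm. The bound on $y$ follows. Normals to $S$ are almost vertical, so $|z|\le2|y(X)|+2|y(\pi X)|$. This gives the height bound.

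(2) For normal fields put $u(\varphi)=Q^{-1}\int\langle z,\varphi\rangle\,d\mu$. Since $\eta_*$ is small, $\mathcal L$ has a Dirichlet inverse $\mathcal G$ on $\Omega_1$. Schauder estimates give $\|\mathcal G\varphi\|_{C^2}\le C\|\varphi\|_{C^1}$. Take a cutoff $\chi$ supported inside $\Omega_1$ and equal to one on $\Omega_2$. For $\varphi$ supported in $\Omega_2$ define
$$v(\varphi)=u(\varphi)-u\big(\mathcal L(\chi\,\mathcal G\varphi)\big).$$
Then $v(\mathcal L\varphi)=0$, and (4.6) gives
$$|(u-v)(\varphi)|\le\varepsilon^{-C}\delta^2\|\varphi\|_{C^1}.\tag{4.14}$$
So $v$ is a Jacobi field with $\|v\|_{C^{J+2}(\Omega_3)}\le\varepsilon^{-C}(b+\delta^2)$.

The minimal surface system for a normal graph $\tilde v$ has the form $\mathcal L\tilde v=\mathcal Q(\tilde v)$, with $\mathcal Q$ vanishing to second order at zero. The contraction principle in $C^{2,1/2}(\Omega_3)$ gives a solution with $\tilde v=v$ on $\partial\Omega_3$ and
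$$\|\tilde v-v\|_{C^{2,1/2}}\le C\|v\|_{C^{2,1/2}}^2\le\varepsilon^{-C}\delta^2.$$
Interior estimates give $\|\tilde v\|_{C^J(\Omega_4)}\le\varepsilon^{-C}(b+\delta^2)$. Multiply $\tilde v$ by a cutoff supported in $\Omega_4$ and equal to one on $\Omega_5$. Let $S'$ be the resulting normal graph. The bound on $\zeta$ holds. Since $\zeta\ll\varepsilon$, the ball $S'(1-\varepsilon)$ lies over $\Omega_6$ and is minimal.

Let $X$ be a support point over $\Omega_5$. Its distance from $\pi X+\tilde v(\pi X)\in S'$ is at most $\varepsilon^{-C}\delta$. So is the angle between the corresponding tangent planes of $S$ and $S'$. Hence
$$z'=z-v(\pi X)+O(\varepsilon^{-C}\delta^2).$$
Given a test field $\varphi'$ for $b(S',1-\varepsilon)$, put $\varphi=\varphi'\circ(\mathrm{id}+\tilde v)$. Then
$$\int\langle z',\varphi'\rangle\,d\mu=Q(u-v)(\varphi^\perp)-\int\langle v,\varphi\rangle\,d\mathsf M+O(\varepsilon^{-C}\delta^2).$$
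This is $O(\varepsilon^{-C}\delta^2)$ by (4.14) and (4.8).

(3) The maps $\pi$, $|\mathbf x|^2$ and $a$, measured in $C^2$, depend in a Lipschitz way on $f\in C^J$. The bound for $H$ follows.

Put $\Phi=(\phi_r/a)\circ\pi$, and define $\Phi'$ in the same way from $S'$. Then $\|\Phi'-\Phi\|_{C^1}\le C\zeta$. Both $\int_S\Phi$ and $\int_{S'}\Phi'$ equal $\int_{\mathbb R^m}\phi(|x|/r)\,dx$. Using $|z|\le\delta$ and (4.8),
$$\tfrac12r^{m-2}(A_{S'}-A_S)=\int(\Phi'-\Phi)\,d\mu=Q\int_S(\Phi'-\Phi)+O(\zeta\delta).$$
Since $S'$ is minimal on the region concerned, the Jacobian of $\pi':S\to S'$ is $1+O(\zeta^2)$ by (4.4). Hence $\int_S\Phi'=\int_{S'}\Phi'+O(\zeta^2)=\int_S\Phi+O(\zeta^2)$. ∎

## 5. The frequency at a point of $\mathcal F$

**Proposition 5.1.** *There are $\varepsilon\in(0,\frac1{100})$, $N_p\in(1,\infty)$, and references $S_j=\operatorname{graph}f_j$ of radii $R_j=(1-\varepsilon)^{3j}R_0$ and curvatures $\eta_j\to0$, with the following properties. Put*
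$$r_j=(1-\varepsilon)R_j,\qquad h_j=H_{S_j}(r_j)^{1/2}/r_j.$$
*Then $0<h_j\to0$, $\frac12\le h_{j+1}/h_j\le2$, $\|f_{j+1}-f_j\|_{R_j}\le h_j^{3/2}$, and*
$$\delta(S_j,R_j)\le\varepsilon^{-m-4}h_j,\qquad b(S_j,R_j)\le h_j^{7/4}.\tag{5.1}$$
*The function $H$ that equals $H_{S_j}$ on $(r_{j+1},r_j]$ satisfies*
$$\lim_{r\downarrow0}H(\theta r)/H(r)=\theta^{2N_p}\qquad(0<\theta\le1).\tag{5.2}$$

*Proof.* Let $L$ be large, depending on $m,n,Q,\beta,R_*$.

**Step 1: a starting scale.** Put $\delta_i=2^{-i}e^{-L}$ and $\varepsilon_i=|\log\delta_i|^{-2}$. Define radii by $\rho_0=e^{-L/\beta}$ and $\rho_{i+1}=(1-\varepsilon_i)^3\rho_i$. Since $\sum\varepsilon_i\le C/L$, all $\rho_i$ are at least $\rho_0/2$.

Start with $\Sigma_0=\mathbb R^m\times\{0\}$, for which $\delta(\Sigma_0,\rho_0)\le\delta_0$ by (3.3). As long as $\delta(\Sigma_i,\rho_i)\le\delta_i$, let $\Sigma_{i+1}$ be given by Lemma 4.3(2) at radius $\rho_i$, with parameters $\varepsilon_i,\delta_i$. The corrections have total $\|\cdot\|_{\rho_0}$ norm at most $\sum\varepsilon_i^{-C}\delta_i\le e^{-L/2}$. So all these graphs are references.

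Suppose the process never stops. Then the graphs converge in $C^J$ to a graph that, near $0$, is minimal and contains $\operatorname{spt}\mu$. By the constancy theorem $0$ is regular, which is a contradiction.

So there is a first $i$ with $\delta(\Sigma_{i+1},\rho_{i+1})>\delta_i/2$. Put
$$T=|\log\delta_i|\ge L,\qquad S_0=\Sigma_{i+1},\qquad r_0=(1-\varepsilon_i)^2\rho_i .$$
Note that $\varepsilon_i=T^{-2}$. At radius $(1-\varepsilon_i)\rho_i$, the reference $S_0$ has height at most $T^Ce^{-T}$ and first moment at most $T^Ce^{-2T}$. By (4.9) and (4.8),
$$T^{-C}e^{-T}\le h_0\le T^Ce^{-T},\qquad N_{S_0}(r_0)\le T^C.$$
Fix $\varepsilon=T^{-C_1}$ with $C_1=C_1(m,n,Q)$ large, and put $R_0=r_0/(1-\varepsilon)$. Then (5.1) holds for $j=0$, and $N_{S_0}(r_0)\le\varepsilon^{-1/4}$.

**Step 2: the induction.** Put
$$t_j=\log(R_0/R_j),\qquad \eta_j=(L+t_j)^{-2},\qquad \sigma=\frac{\beta}{4(m+2)}.$$
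Since $t_j\ge3j\varepsilon$, we have $\sum_j\varepsilon\eta_j\le C/L$. We construct references $S_j$ of radius $R_j$ and curvature $\eta_j$ that satisfy (5.1) and
$$0<h_j\le e^{-\sigma T/2-\beta t_j/2},\qquad N_{S_j}(r_j)\le\varepsilon^{-1/2}.\tag{5.3}$$
This holds for $j=0$. Assume it holds up to $j$, and apply Section 4 to $S_j$ with $\delta=\varepsilon^{-m-4}h_j$.

The number $1/\varepsilon$ is a fixed power of $T$. By (5.3), for $L$ large, any fixed positive power of $h_j$ is therefore smaller than $\eta_j$ times any fixed power of $\varepsilon$. By (4.2), the same is true of $\omega(\delta)$. The required size of $L$ does not depend on $j$ or on $T\ge L$. So the standing assumption and the hypotheses of Lemma 4.2 hold.

*The next reference.* Let $S_{j+1}$ be given by Lemma 4.3(2). Then $\|f_{j+1}-f_j\|_{R_j}\le\varepsilon^{-C}h_j^{7/4}\le h_j^{3/2}$. For $2\le k\le J$ and some $c=c(m,\beta)>0$,
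$$R_{j+1}^{k-1}|D^kf_{j+1}|\le e^{-L/2-t_{j+1}}+\sum_{l\le j}e^{t_l-t_{j+1}}h_l^{3/2}\le e^{-c(L+t_{j+1})}\le\eta_{j+1}^{J}.$$
Also $|Df_{j+1}|\le e^{-L/2}+\sum_{l\le j}h_l^{3/2}\le\eta_*$. Since $0\in\operatorname{spt}\mu$, we have $|f_{j+1}(0)|\le3\delta R_j$. Thus $S_{j+1}$ is a reference of radius $R_{j+1}$ and curvature $\eta_{j+1}$.

*The frequency bound.* By (4.12), $\log\max(N_{S_j},1)$ increases by at most $C\varepsilon\eta_j$ as $r$ decreases from $r_j$ to $r_{j+1}$. With (4.10), this gives $|N_{S_j}|\le2\varepsilon^{-1/2}$ on that interval. Lemma 4.3(3) and (4.10) then give
$$|N_{S_{j+1}}-N_{S_j}|+|\log H_{S_{j+1}}-\log H_{S_j}|\le\varepsilon^{-C}h_j^{1/2}\le\varepsilon\eta_j\qquad\text{at }r_{j+1}.\tag{5.4}$$
Summing over all steps, $N_{S_{j+1}}(r_{j+1})\le e^{C/L}\varepsilon^{-1/4}\le\varepsilon^{-1/2}$.

*The bounds (5.1).* From (4.10), (5.4) and the monotonicity of $r^mH$,
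$$h_j/2\le h_{j+1}\le e^{(m+2)(t_{j+1}-t_j)}h_j\le 2h_j.\tag{5.5}$$
By (4.9), $\delta(S_j,(1-\varepsilon)r_j)\le\varepsilon^{-m-3}h_j$. Since $R_{j+1}=(1-\varepsilon)^2r_j$, it follows that
$$\delta(S_{j+1},R_{j+1})\le2\varepsilon^{-m-3}h_j\le\varepsilon^{-m-4}h_{j+1}.$$
Also $b(S_{j+1},R_{j+1})\le\varepsilon^{-C}h_j^2\le h_{j+1}^{7/4}$.

*The decay.* Lemma 4.3(1), applied to $S_{j+1}$, gives $h_{j+1}\le\varepsilon^{-C}(R_{j+1}^\beta+h_{j+1}^{7/4})$. Absorbing the last term, and separately iterating (5.5), we get
$$h_{j+1}\le T^Ce^{-\beta t_{j+1}},\qquad h_{j+1}\le T^Ce^{-T+(m+2)t_{j+1}}.$$
The geometric mean with weights $1-\sigma$ and $\sigma$ gives $h_{j+1}\le T^Ce^{-\sigma T-\beta t_{j+1}/2}$. This proves (5.3) and closes the induction.

**Step 3: the limit.** Define $H,N,F,\eta$ piecewise, using $S_j$ and $\eta_j$ on $(r_{j+1},r_j]$. Then $\int_0^{r_0}\eta\,dr/r<\infty$, and the jumps (5.4) are summable. By (4.12), $\max(N,1)$ has a finite limit $N_p\ge1$ as $r\downarrow0$.

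Suppose $N_p=1$. Put $N_*=1+\beta/4$ and $\Xi=2N_*-1-N$. For small $r$ we have $N\le N_*$ and $\beta/4\le\Xi\le C$. The identity
$$(F-1)(F-N)=(F-N_*)^2+\Xi(F-N_*)+(N_*-1)(N_*-N)$$
and (4.11) give $\dot N\ge2\Xi(F-N_*)-C\eta$. With (4.10), this yields
$$r\partial_r\log\big(r^{-2N_*}\,\Xi H\big)\le C\eta/\beta .$$
Integrating toward zero and including the jumps, we get $H(r)\ge cr^{2N_*}$ for some $c>0$. Thus $h_j^2\ge c\,r_j^{\beta/2}$, contradicting (5.3).

So $N\to N_p>1$. Now (4.12) shows that $(F-N)^2$ is integrable near zero with respect to $dr/r$. Integrating $\dot H/H=2F+O(\eta)$ over $[\theta r,r]$, and using (5.4), proves (5.2). ∎

## 6. The dimension of $\mathcal F$

In the blow-up arguments below, constants may depend on $p$.

### 6.1. Blow-ups

Take any sequence of indices $j\to\infty$ and dilate by $1/R_j$. By Lemma 4.3(1) and $\eta_j\to0$, the graphs $S_j$ converge locally in $C^J$ to $\mathbb R^m$. Divide their measures $\mathsf H,\mathsf I,\mathsf B,\mathsf D,\mathsf M$ by $h_j^2$. By (4.8) and (5.1), a subsequence converges weakly to measures on $B_{1/2}\subset\mathbb R^m$. We denote the limits by the same letters.

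The limits satisfy (4.1). Lemma 4.1 gives
$$\nabla\mathsf H=2\mathsf I,\quad \operatorname{div}\mathsf I=\mathsf D=\operatorname{tr}\mathsf B,\quad \nabla\mathsf M=\operatorname{div}\mathsf B,\quad 2\mathsf M\le\mathsf D,\quad |\mathsf M|\le C(\mathsf D+\mathsf H).\tag{6.1}$$
For the last inequality, use (4.7) with an arbitrarily small fixed parameter in place of $\varepsilon$. This is allowed because $h_j\to0$.

For $|x_0|\le\frac1{100}$ and $r\le\frac18$, define $H_{x_0},I_{x_0},G_{x_0},D_{x_0},A_{x_0}$ from the limit measures as in §4.3, with $a=1$ and $\mathbf x=x-x_0$. By (6.1), they satisfy (4.13) with no error terms.

For fixed $r$, the index $k$ with $rR_j\in(r_{k+1},r_k]$ differs from $j$ by a bounded amount. Hence $\|f_k-f_j\|_{R_j}=O(h_j^{3/2})$, and $H_{S_j}(rR_j)=H(rR_j)+o(h_j^2R_j^2)$. So (5.2) gives
$$H_0(r)=c\,r^{2N_p}\quad\text{with }c>0.\tag{6.2}$$

**Lemma 6.1.** *Let $0<s\le\frac1{100}$. There are no linearly independent $x_1,\dots,x_{m-1}\in\overline B_s$ such that each $r^{-2N_p}H_{x_i}(r)$ is constant on $(0,10s]$.*

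*Proof.* Suppose there are. Put $x_0=0$ and $N=N_p$. At each center $x_i$, $0\le i\le m-1$, we have $D=I=NH$ for $r<10s$. The formula for $\dot A$ and (4.1) give
$$r\partial_r\big(r^{-2}(D-A)\big)=-2r^{-2}(G-2NI+N^2H)\le0.$$
By (6.1), $0\le D-A\le Cr^{2N}$. Since $N>1$, the nonnegative, nonincreasing function $r^{-2}(D-A)$ tends to zero as $r\downarrow0$. So it vanishes identically, and so does $G-2NI+N^2H$.

It follows that $2\mathsf M=\mathsf D$ on $B_{10s}(x_i)$, and that the matrix (4.1) annihilates $(x-x_i,-N)$ there. In particular $\mathsf B\,(x-x_i)=N\mathsf I$. Subtracting these identities gives $\mathsf Bx_i=0$ on $B_{9s}$.

Hence $\mathsf B=\mathsf D\,v\otimes v$ on $B_{9s}$, where $v$ is a unit vector orthogonal to all the $x_i$. The equation $\nabla\mathsf M=\operatorname{div}\mathsf B$ becomes $\frac12\nabla\mathsf D=(\partial_v\mathsf D)v$, which forces $\nabla\mathsf D=0$. Thus $D_0(r)$ is a constant times $r^2$ for small $r$. This contradicts $D_0=NH_0$, (6.2) and $N>1$. ∎

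### 6.2. Comparing different centers

The references $S_j$ depend on $p$. To compare different points we use the intrinsic quantity
$$\mathcal E(q,r)=\inf_\Sigma\ r^{-m}\int\psi(|X-q|/r)\operatorname{dist}(X,\Sigma)^2\,d\mu .$$
Here $\Sigma$ ranges over minimal graphs of functions $g$ over flat $m$-disks with center $q$ and radius $2r$, subject to $|g|/r+|Dg|+r|D^2g|\le1$.

**Lemma 6.2.** *Along a blow-up sequence, suppose $q_j/R_j\to x_0\in\overline B_{1/100}\subset\mathbb R^m$ and $s_j/R_j\to r\in(0,\frac18]$. Then*
$$(h_jR_j)^{-2}\mathcal E(q_j,s_j)\to H_{x_0}(r).$$

*Proof.* Work in the dilated picture. Taking $\Sigma$ to be a piece of $S_j$ gives the upper bound.

For the lower bound, choose $\Sigma_j$ attaining the infimum up to $o(h_j^2)$. A subsequence converges in $C^1$ to a graph. That graph contains $B_r(x_0)$, because the dilated varifolds converge to $Q|\mathbb R^m|$. So near each compact subset of $B_r(x_0)$, $\Sigma_j$ is the normal graph over $S_j$ of a field $w_j$. By interior regularity $w_j\to0$ smoothly. On the support in this region,
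$$\operatorname{dist}(X,\Sigma_j)=(1+o(1))\,|z-w_j(\pi X)|.$$

The upper bound and (5.1) give $\int|w_j|^2d\mu=O(h_j^2)$ locally. By (4.8), the same holds with $\operatorname{vol}_{S_j}$ in place of $\mu$. Since $S_j$ and $\Sigma_j$ are both minimal, $w_j$ solves a homogeneous linear elliptic system with locally uniformly smooth coefficients. Hence $\|w_j\|_{C^1}=O(h_j)$ locally.

Take $\chi\in C^1_c(B_r(x_0))$ with $0\le\chi\le\psi(|\cdot-x_0|/r)$, and regard it as a function on $S_j$. The first moment bound in (5.1) gives
$$\int\chi|z-w_j|^2d\mu\ge\int\chi|z|^2d\mu-2\int\langle z,\chi w_j\rangle\,d\mu=\int\chi|z|^2d\mu+O(h_j^{11/4}).$$
Divide by $h_j^2$, pass to the limit, and take the supremum over $\chi$. ∎

Every small radius lies in $[R_j/16,R_j/8]$ for some $j$. So Lemma 6.2 and (6.2) show that, for every $p\in\mathcal F$, we have $\mathcal E(p,r)>0$ for small $r$ and
$$\mathcal E(p,\theta r)/\mathcal E(p,r)\to\theta^{2N_p}\quad\text{as }r\downarrow0,\text{ locally uniformly in }\theta\in(0,1].\tag{6.3}$$

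### 6.3. Proof of Theorem 1(1)

Fix $\rho\in(0,1)$. For $p\in\mathcal F$, let $Y_k(p,s)$ be the set of $q\in\operatorname{spt}\mu$ with $|q-p|\le s$ and
$$\big|\mathcal E(q,10\theta s)-\theta^{2N_p}\mathcal E(q,10s)\big|\le k^{-1}\mathcal E(q,10s)\qquad\text{for all }\theta\in[1/k,1].$$

*Claim.* There is $k=k(p,\rho)$ such that, for all $s\le1/k$, the set $Y_k(p,s)$ lies within $\rho s$ of an affine $(m-2)$-plane.

Otherwise there are $s_k\to0$ and $\rho s_k$-independent tuples $p,q_k^1,\dots,q_k^{m-1}$ with $q^i_k\in Y_k(p,s_k)$. Choose $j=j(k)$ with $s_k/R_j\in[\frac1{200},\frac1{100}]$, and blow up at $p$. Along a subsequence $s_k/R_j\to s$. The dilated points converge to linearly independent $x_1,\dots,x_{m-1}\in\overline B_s$, which lie in $\mathbb R^m$ by (3.3). Lemma 6.2 gives
$$H_{x_i}(10\theta s)=\theta^{2N_p}H_{x_i}(10s)\qquad(0<\theta\le1).$$
This contradicts Lemma 6.1 and proves the claim.

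By (6.3), we can split $\mathcal F$ into countably many sets $Y$, on each of which:

* $k(p,\rho)$ equals a constant $k$;
* $|\theta^{2N_p}-\theta^{2N_q}|\le1/(2k)$ for $p,q\in Y$ and $\theta\in[1/k,1]$;
* the error in (6.3) is at most $1/(2k)$ for $\theta\in[1/k,1]$ and all $r$ below a common threshold.

Then $Y\cap\overline{\mathbf B}_s(p)\subset Y_k(p,s)$ for all $p\in Y$ and all $s$ below a common threshold. By the claim, for such $s$, a subset of $Y$ of diameter at most $s$ splits into at most $C(m,n)\rho^{2-m}$ sets of diameter at most $\rho s$. Iteration gives $\dim_{\mathcal H}Y\le m-2+\log C(m,n)/\log(1/\rho)$.

The same bound holds for the countable union $\mathcal F$. Letting $\rho\downarrow0$ gives $\dim_{\mathcal H}\mathcal F\le m-2$. With (3.2), this proves Theorem 1(1). ∎

## 7. Proof of Theorem 1(2)

Let $Z$ consist of $\operatorname{Br}V$ and of the points where the conclusion of Theorem 2 fails for every $\alpha>0$. Then $\dim_{\mathcal H}Z\le m-2$. At $p\in\operatorname{Sing}V\setminus Z$, the unique tangent cone is a non-planar open book. Let $L_p$ be its spine. The seminorm
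$$|v|_p=\sup\Big\{\int\partial_vg\,d\|\mathbf C_p\|:\ g\in C_c^2(\mathbf B_1),\ \|g\|_{C^2}\le1\Big\}$$
vanishes exactly on $L_p$.

Split $\operatorname{Sing}V\setminus Z$ into countably many sets of small diameter. On each, require that $\Theta$ is bounded, that (1.1) holds with a common exponent, constant and range of radii, and that $|v|_p\ge c\operatorname{dist}(v,L_p)$ with a common $c>0$. Let $p\ne q$ lie in one such set, and put $r=|p-q|$.

If $v=(q-p)/r$, then stationarity, together with (2.1) and (1.1) at $p$ and $q$, gives
$$\int\partial_vg\,d\mu_{p,r}=\int P^\perp v\cdot\nabla g\,d\mu_{p,r}=O(r^\alpha).$$
If $v$ is a unit vector in $L_q$, the left side is also $O(r^\alpha)$, by (1.1) at $q$ with radius $2r$. In both cases, (1.1) at $p$ gives $|v|_p=O(r^\alpha)$. Therefore
$$\operatorname{dist}(q-p,L_p)\le C|p-q|^{1+\alpha},\qquad \operatorname{dist}(L_p,L_q)\le C|p-q|^\alpha ,$$
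the second distance being taken in the Grassmannian.

So each set is locally a graph over a subset of an $(m-1)$-plane, with $1$-jets satisfying Whitney's $C^{1,\alpha}$ conditions. Whitney's extension theorem gives the required submanifolds. Since $\mathcal H^{m-1}(Z)=0$, the set $\operatorname{Sing}V$ is countably $\mathcal H^{m-1}$-rectifiable. ∎
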